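\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[boxruled]{algorithm2e}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\bm{e}}
\newcommand{\g}{\bm{g}}
\newcommand{\n}{\bm{n}}
\newcommand{\p}{\bm{p}}
\newcommand{\bu}{\bm{u}}
\newcommand{\x}{\bm{x}}
\newcommand{\y}{\bm{y}}
\newcommand{\z}{\bm{z}}
\newcommand{\bz}{\bm{0}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\prox}{\operatorname{prox}}

\title{A potential-based linear lower bound for chasing convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

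\begin{abstract}
We determine the order of the competitive ratio of convex body chasing. In $d$-dimensional Euclidean space this ratio was known to lie between $\sqrt d$ (Friedman and Linial) and $d$ (Sellke). We prove that it is at least $d/250$, even for randomized algorithms. It follows that the ratio is $\Theta(d)$ in every $d$-dimensional normed space. In $\ell_1^d$ we show that it equals $d$. For $T\ge d$ requests in Euclidean space we obtain the lower bound $\Omega(\min\{d,\sqrt{d\log T/\log d}\})$, which is within a factor $O(\sqrt{\log d})$ of the known upper bound. The proofs use a potential argument that resembles, in reverse, one that Paquette and Vavasis use for geometric descent, and they apply it recursively, one scale at a time.

Run in the usual direction, a related argument gives an $O(\kappa^{1/3})$-competitive algorithm for chasing functions of condition number $\kappa$ in any dimension. This improves the $O(\sqrt\kappa)$ bound of Argue, Gupta and Guruganesh and matches their lower bound.
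\end{abstract}

\section{Chasing problems}

We study online problems of the form
\begin{equation}\label{eq:cbc}
\min_{\x_1,\ldots,\x_T}\ \sum_{t=1}^T\norm{\x_t-\x_{t-1}}\quad\text{subject to}\quad \x_t\in K_t,\quad t=1,\ldots,T,
\end{equation}
where $\x_0=\bz$ and the \emph{requests} $K_t$ are nonempty compact convex subsets of a $d$-dimensional real normed space $X$. The player must choose $\x_t$ after seeing $K_t$ and before seeing $K_{t+1}$. This is \emph{convex body chasing}. Write $\OPT$ for the optimal value of \eqref{eq:cbc}. An algorithm, possibly randomized, is \emph{$\rho$-competitive} if there is a constant $b$ such that its expected cost is at most $\rho\cdot\OPT+b$ on every fixed sequence of requests. We denote the infimum of the attainable $\rho$ by $\rho(X)$, and by $\rho(X,T)$ when there are at most $T$ requests.

In the companion problem of \emph{convex function chasing}, the requests are convex functions $f_t:X\to[0,\infty)$ and the cost is
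\begin{equation}\label{eq:cfc}
\sum_{t=1}^T\bigl(\norm{\x_t-\x_{t-1}}+f_t(\x_t)\bigr).
\end{equation}
These two problems are the basic models for online convex optimization in which changing a decision has a price. Capacity provisioning in data centers is a standard example \cite{LWAT}.

Friedman and Linial \cite{FL} introduced \eqref{eq:cbc} in 1993, and the lower bound $\rho(\ell_2^d)\ge\sqrt d$ goes back to their paper. Finiteness of the ratio for $d\ge3$ was first proved by Bubeck, Lee, Li and Sellke \cite{BLLS}, with a bound exponential in $d$. Argue, Gupta, Guruganesh and Tang \cite{AGGT} and Sellke \cite{Sellke} then obtained linear bounds using Steiner points. Sellke's results are
\begin{equation}\label{eq:sellke}
\rho(X)\le d\quad\text{for every $X$},\qquad \rho(\ell_2^d,T)=O\bigl(\sqrt{d\log T}\bigr),
\end{equation}
together with the ratio $d+1$ for \eqref{eq:cfc}. The first bound is exact for $\ell_\infty^d$. In Euclidean space these papers leave a gap between $\sqrt d$ and $d$. Two facts point toward its lower end: the second bound in \eqref{eq:sellke}, and the ratio $O(\sqrt{d\log d})$ of Bubeck, Klartag, Lee, Li and Sellke \cite{BKLLS} for nested requests. We know of no earlier lower bound that grows faster than $\sqrt d$, in either $\ell_2^d$ or $\ell_1^d$. We show here that the upper end is the correct one.

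Our potential resembles the one in the analysis of first-order methods by Paquette and Vavasis \cite{PV}, which builds on work of Karimi and Vavasis \cite{KV} and on geometric descent \cite{BLS,CML}. They compare a method with an idealized one that knows the minimizer. Their potential is the squared distance from an auxiliary point $\y_k$ to the minimizer plus a weighted objective gap. In the convex case $\y_k$ moves against a (prox-)gradient $\g_k$ taken at a second point $\z_k$. The one term of uncertain sign in the change of the potential is controlled by choosing $\z_k$ so that $\g_k^T(\y_k-\z_k)\ge0$. In our setting the roles are exchanged. The player chooses $\z_k$, and an adversary chooses $\g_k$ so that the opposite inequality holds. The potential then increases, and the player falls behind an idealized chaser that knows where $\y_k$ will end.

The advantage gained in this way is only of lower order. To make it count, we let the objective value set the size of a smaller chasing problem, in which the player already pays $C$ times the optimum. Section~\ref{sec:adv} defines the adversaries that can be composed in this manner, and Section~\ref{sec:geom} shows that the composition preserves convexity. In Section~\ref{sec:euclid} we prove that one more Euclidean coordinate raises $C$ by an absolute constant, which gives $\rho(\ell_2^d)\ge d/250$. Section~\ref{sec:norms} extends the linear bound to all norms and proves $\rho(\ell_1^d)=d$.

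Several ingredients have precedents. Recursion through a game in which the player's service cost is inflated is the method of unfair metrical task systems \cite{BKRS,Seiden}. Bubeck, Coester and Rabani \cite{BCR} accumulate square-root fluctuations recursively in their lower bound for the $k$-server problem. Square-root regret for two experts is due to Cover \cite{Cover}. Adversaries that compare the player with a reference point appear in the lower bound of $2$ for \eqref{eq:cfc} on the line \cite{AQ,AS}, and an extra coordinate is used to simulate a function value in \cite{BLLS}. The new steps are a recursion that needs only one coordinate per level and a way to keep its gain under the Euclidean norm.

Finally, Section~\ref{sec:kappa} treats \eqref{eq:cfc} for smooth, strongly convex functions of condition number $\kappa$. Argue, Gupta and Guruganesh \cite{AGG} placed the best dimension-free ratio between $\Omega(\kappa^{1/3})$ and $O(\sqrt\kappa)$. We attain $O(\kappa^{1/3})$ by combining a short step with a long step, as geometric descent does.

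\section{Adversaries}\label{sec:adv}

We write $\ell_p^d$ for $\R^d$ with the $p$-norm, $\e_1,\e_2,\ldots$ for the coordinate vectors, and $B(\x,r)$ for a closed ball. A sequence with $\x_t\in K_t$ for all $t\ge1$ is a \emph{feasible path}. Its \emph{length} is $\sum_t\norm{\x_t-\x_{t-1}}$. Paths start at $\bz$ unless we say otherwise.

Consider a rule that, given the player's responses so far, either issues another request or stops. We call it a \emph{$(C,N)$-adversary} in $X$ if the following hold for every feasible sequence of responses.
\begin{itemize}
\item[(A1)] At most $N$ requests are issued.
\item[(A2)] The player's path has length at least $C$.
\item[(A3)] Some feasible path for the issued requests has length at most $1$.
\item[(A4)] Every request lies in $B(\bz,1/2)$, and the last request is $\{\bz\}$.
\end{itemize}
Condition (A4) is needed only for the recursion. The next lemma contains the standard observation that randomization does not help in convex problems.

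\begin{lem}\label{lem:ratio}
If a rule in $X$ satisfies {\rm(A1)--(A3)}, then $\rho(X)\ge\rho(X,N)\ge C$.
\end{lem}

\begin{proof}
Take an algorithm that is $\rho$-competitive on sequences of at most $N$ requests. Its mean position $\mathbb E\x_t$ depends only on $K_1,\ldots,K_t$ and lies in $K_t$. By Jensen's inequality, the length of the mean path is at most the expected cost. We may therefore assume that the algorithm is deterministic. Playing the rule against it, with all sets dilated by $\lambda>0$, produces a fixed request sequence for which $\lambda C\le\rho\lambda+b$. Now let $\lambda\to\infty$.
\end{proof}

The recursion starts from the classical example, closed up into a loop.

\begin{lem}[Cube adversary, after \cite{FL}]\label{lem:cube}
There is a $\bigl((\sqrt m+1)/2,\,m+1\bigr)$-adversary in $\ell_2^m$. Also, $\rho(\ell_2^m,m)\ge\sqrt m$.
\end{lem}

\begin{proof}
Let $a=1/(2\sqrt m)$. For $t=1,\ldots,m$, choose $\sigma_t\in\{\pm1\}$ with $\sigma_t\e_t^T\x_{t-1}\le0$ and request
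\[
\{\x\in[-a,a]^m:\ \e_i^T\x=\sigma_ia\text{ for }i\le t\}.
\]
Each request costs the player at least $a$, for a total of $\sqrt m/2$. A single move of length $1/2$ to the vertex $a(\sigma_1,\ldots,\sigma_m)$ serves all of them. After rescaling, Lemma~\ref{lem:ratio} gives the second claim. For the first claim, add the request $\{\bz\}$, which costs both paths a further $1/2$.
\end{proof}

\section{Geometric lemmas}\label{sec:geom}

Fix a $(C,N)$-adversary $\mathcal A$ in $X$, an integer $m\ge1$ and a width $w>0$. Let $Q=[-1,1]^m\subset\ell_2^m$, and write points of $X\times\R^m$ as $(\bu,w\z)$. A \emph{weight} is an affine function $f(\z)=a+\g^T\z$ that is nonnegative on $Q$. For a request $K\subset X$, define
\begin{equation}\label{eq:lift}
K[f]=\bigl\{(f(\z)\p,\ w\z):\ \p\in K,\ \z\in Q\bigr\}.
\end{equation}
The slice of this set at $\z$ is $K$ dilated by $f(\z)$.

\begin{lem}[Convexity of the lifted request]\label{lem:convex}
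The set $K[f]$ is nonempty, compact and convex.
\end{lem}

\begin{proof}
It is a continuous image of $K\times Q$, so only convexity needs proof. Let $\p,\p'\in K$, $\z,\z'\in Q$ and $\lambda\in[0,1]$, and put $\z''=\lambda\z+(1-\lambda)\z'$. The numbers $\lambda f(\z)$ and $(1-\lambda)f(\z')$ are nonnegative and add up to $f(\z'')$. Hence
\[
\lambda f(\z)\p+(1-\lambda)f(\z')\p'=f(\z'')\p''
\]
for some $\p''$ on the segment $[\p,\p']$.
\end{proof}

An \emph{episode with weight $f$} begins with the player at a point $(\bz,w\z)$, $\z\in Q$, and runs a fresh copy of $\mathcal A$. Whenever $\mathcal A$ requests $K$, we request $K[f]$. When the player answers $(\bu,w\z)$, we pass to $\mathcal A$ a point $\p\in K$ with $\bu=f(\z)\p$. If $f(\z)=0$, any point of $K$ will do. By (A4), the episode ends with $\bu=\bz$, so episodes with different weights can follow one another.

The player can shrink an episode by moving $\z$ while it is in progress. The following lemma limits what this can save.

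\begin{lem}[Cost of an episode to the player]\label{lem:player}
Suppose an episode with weight $f(\z)=a+\g^T\z$ begins at $(\bz,w\z_0)$ and has responses $(\bu_t,w\z_t)$. Put $\bu_0=\bz$ and
\[
U=\sum_t\norm{\bu_t-\bu_{t-1}},\qquad V=w\sum_t\norm{\z_t-\z_{t-1}},\qquad \beta=\frac{(C+1/2)\norm{\g}}{w}.
\]
Then
\begin{equation}\label{eq:UV}
U+\beta V\ge Cf(\z_0).
\end{equation}
If $X=\ell_2^d$, the Euclidean length of the player's path in the episode is at least $Cf(\z_0)/\sqrt{1+\beta^2}$.
\end{lem}

\begin{proof}
Let $\p_t$ be the points passed to $\mathcal A$, with $\p_0=\bz$. We have
\[
\bu_t-\bu_{t-1}=f(\z_t)(\p_t-\p_{t-1})+\bigl(f(\z_t)-f(\z_{t-1})\bigr)\p_{t-1}.
\]
Conditions (A2) and (A4) give $\sum_t\norm{\p_t-\p_{t-1}}\ge C$ and $\norm{\p_{t-1}}\le1/2$. Since $f\ge0$ on $Q$, it follows that
\[
U\ \ge\ C\min_tf(\z_t)-\frac{\norm{\g}V}{2w}\ \ge\ C\left(f(\z_0)-\frac{\norm{\g}V}{w}\right)-\frac{\norm{\g}V}{2w}.
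\]
This is \eqref{eq:UV}. In the Euclidean case, the triangle inequality in $\R^2$ shows that the length is at least $\sqrt{U^2+V^2}$. By the Cauchy--Schwarz inequality, this is at least $(U+\beta V)/\sqrt{1+\beta^2}$.
\end{proof}

A chaser that sees the whole episode in advance avoids the factor $C$. It can also spread a change of $\z$ over the moves that it must make anyway.

\begin{lem}[Cost of an episode in hindsight]\label{lem:offline}
Consider the requests issued in a completed episode with weight $f$.
\begin{itemize}
\item[(a)] For every $\z\in Q$ there is a feasible path from $(\bz,w\z)$ to itself that keeps $\z$ fixed and has length at most $f(\z)$.
\item[(b)] Suppose $X=\ell_2^d$ and $f\equiv a$ is constant. For all $\z',\z''\in Q$ there is a feasible path from $(\bz,w\z')$ to $(\bz,w\z'')$ of Euclidean length at most $\sqrt{a^2+w^2\norm{\z''-\z'}^2}$.
\end{itemize}
\end{lem}

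\begin{proof}
Let $\p_t^*$ be the path that (A3) provides for this copy of $\mathcal A$. It starts and ends at $\bz$. For (a), use $(f(\z)\p_t^*,w\z)$.

For (b), choose numbers $\lambda_t\ge\norm{\p_t^*-\p_{t-1}^*}$ with sum $1$, and use $(a\p_t^*,w\z_t^*)$ with
\[
\z_t^*=\z'+(\lambda_1+\cdots+\lambda_t)(\z''-\z').
\]
Step $t$ has length at most $\lambda_t\sqrt{a^2+w^2\norm{\z''-\z'}^2}$. Summing over $t$ proves the claim.
\end{proof}

\section{Idealized chaser in Euclidean space}\label{sec:euclid}

Algorithm~\ref{alg:adv} turns an adversary in $\ell_2^d$ into a stronger one in $\ell_2^{d+m}$. We compare the player with an \emph{idealized chaser} that knows all the requests, and hence the vertex $\z^*$ selected in Step~3. This chaser travels to $\z^*$ during Step~1, keeps $\z=\z^*$ during Step~2, and returns to the origin during Step~3.

\begin{algorithm}[ht!]
\textbf{Input:} an integer $m\ge1$ and a $(C,N)$-adversary in $\ell_2^d$ with $C\ge(\sqrt m+1)/2$.\\
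\textbf{Set:} $s=\lceil10C/\sqrt m\,\rceil$, \ $w=(C+1/2)\sqrt{2s}$, \ $M=ms^2/2$, \ $\y_1=\bz\in\R^m$, \ $j=1$.\\[4pt]
\begin{minipage}{0.92\textwidth}
\begin{enumerate}
\item \textbf{Opening:} Play an episode with constant weight $M$.
\item \textbf{Tilted episodes:} For $b=1,\ldots,m$, repeat the following until $|\e_b^T\y_j|=1$ or $s^2$ episodes have been played for this $b$.
\begin{itemize}
\item Let $(\bz,w\z_j)$ be the player's position. Choose $\g_j\in\{\e_b,-\e_b\}$ with
\begin{equation}\label{eq:sign}
\g_j^T(\y_j-\z_j)\le0.
\end{equation}
\item Play an episode with weight $f_j(\z)=1+\g_j^T\z$.
\item Set $\y_{j+1}=\y_j-\g_j/s$ and increase $j$ by one.
\end{itemize}
\item \textbf{Closing:} Let $J$ be the number of tilted episodes, let $\z^*\in\{\pm1\}^m$ be a vertex nearest to $\y_{J+1}$, and set
\[
P=ms^2-\sum_{j=1}^Jf_j(\z^*).
\]
Play an episode with constant weight $M+P$. Then request $\{\bz\}$.
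\end{enumerate}
\end{minipage}
\caption{Adversary with $m$ additional coordinates, before rescaling}
\label{alg:adv}
\end{algorithm}

\begin{remark}
From here on the index $j$ counts episodes, and $\z_j$ refers to the start of episode $j$. Each coordinate of $\y_j$ is a multiple of $1/s$ and is no longer changed once it reaches $\pm1$, so $\y_j\in Q$.
\end{remark}

\begin{remark}
The parameters balance three effects. For $m=1$, as fractions of the total weight, the player's regret is of order $1/s$, the player's saving from moving within episodes is of order $C^2/w^2$, and the idealized chaser's travel costs order $w^2/s^4$. The first dominates when $s$ is a large multiple of $C$ and $w^2$ is of order $C^2s$. The ratio is then multiplied by $1+\Omega(1/C)$.
\end{remark}

For a point $\z^*\in\R^m$, define the potential
\begin{equation}\label{eq:potential}
\Phi_j=\norm{\y_j-\z^*}^2+\frac2s\sum_{i<j}\bigl(f_i(\z_i)-f_i(\z^*)\bigr).
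\end{equation}
The next lemma holds for every $\z^*$ at once, which is why $\z^*$ may be selected at the end.

\begin{lem}[Growth of the potential]\label{lem:potential}
Suppose $\norm{\g_j}=1$, $f_j(\z)=1+\g_j^T\z$, $\y_{j+1}=\y_j-\g_j/s$, and \eqref{eq:sign} holds. Then $\Phi_{j+1}\ge\Phi_j+1/s^2$.
\end{lem}

\begin{proof}
Expanding the square gives
\[
\Phi_{j+1}-\Phi_j=\frac1{s^2}-\frac2s\,\g_j^T(\y_j-\z^*)+\frac2s\,\g_j^T(\z_j-\z^*)=\frac1{s^2}-\frac2s\,\g_j^T(\y_j-\z_j).
\]
Now apply \eqref{eq:sign}.
\end{proof}

\begin{cor}\label{cor:regret}
In Algorithm~\ref{alg:adv}, let $H=\sum_{j=1}^Jf_j(\z_j)$ and $H^*=\sum_{j=1}^Jf_j(\z^*)$. Then
\[
H\ge H^*+\frac{ms}2\qquad\text{and}\qquad 0\le H^*\le ms^2.
\]
In particular, $0\le P\le ms^2$.
\end{cor}

\begin{proof}
Write $\y_{J+1}=(\eta_1,\ldots,\eta_m)$, and let $J_b$ be the number of episodes played for coordinate $b$. We have $\Phi_1=m$ and $\norm{\y_{J+1}-\z^*}^2=\sum_b(1-|\eta_b|)^2$. Lemma~\ref{lem:potential} therefore gives
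\[
\frac2s(H-H^*)\ \ge\ \sum_{b=1}^m\left(1+\frac{J_b}{s^2}-(1-|\eta_b|)^2\right).
\]
For each $b$ we have $|\eta_b|\le1$, and either $J_b=s^2$ or $|\eta_b|=1$. Every summand is thus at least $1$, which proves the first claim.

Since $\sum_j\g_j=-s\y_{J+1}$, we also have $H^*=J-s\sum_b|\eta_b|\le ms^2$. Finally, $H^*\ge0$ because each $f_j$ is nonnegative on $Q$.
\end{proof}

\begin{thm}[Gain from additional coordinates]\label{thm:step}
Suppose $\ell_2^d$ has a $(C,N)$-adversary with $C\ge(\sqrt m+1)/2$, and let $s=\lceil10C/\sqrt m\,\rceil$. Then $\ell_2^{d+m}$ has a
\[
\Bigl(C+\frac{\sqrt m}{250},\ (ms^2+3)N\Bigr)\text{-adversary}.
\]
\end{thm}

\begin{proof}
We run Algorithm~\ref{alg:adv} and divide all requests by
\[
\Lambda=ms^2+2\sqrt{M^2+mw^2},
\]
a number that does not depend on the responses. The lengths below are computed before this division. The requests are admissible by Lemma~\ref{lem:convex}. There are at most $ms^2+2$ episodes and one further request, so (A1) holds.

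Every point $(\bu,w\z)$ of a request has $\norm{w\z}\le w\sqrt m$. Since $s\ge5$, all weights are at most $M+ms^2$ on $Q$, and so $\norm{\bu}\le(M+ms^2)/2$. The norm of the point is therefore at most $ms^2/2+\sqrt{M^2+mw^2}=\Lambda/2$. This gives (A4).

Next, consider the idealized chaser. Apply Lemma~\ref{lem:offline}(b) to the opening and closing episodes and Lemma~\ref{lem:offline}(a) to the tilted ones. The resulting feasible path has length at most
\[
\sqrt{M^2+mw^2}+H^*+\sqrt{(M+P)^2+mw^2}\ \le\ 2\sqrt{M^2+mw^2}+H^*+P=\Lambda,
\]
which gives (A3). To bound $\Lambda$, note that $C\ge1$ and $C^2\le ms^2/100$. Hence
\begin{equation}\label{eq:budget}
\Lambda\le ms^2+2M+\frac{mw^2}{M}=2ms^2+\frac{4(C+1/2)^2}{s}\le2ms^2+\frac{9C^2}{s}\le2ms^2+\frac{ms}{10}.
\end{equation}

It remains to bound the player's length $\mathcal L$. Lemma~\ref{lem:player} applies with $\beta=0$ in the opening and closing episodes, and with $\beta^2=1/(2s)$ in the tilted ones. Using Corollary~\ref{cor:regret} and $P+H^*=ms^2$, we obtain
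\begin{equation}\label{eq:player}
\begin{aligned}
\frac{\mathcal L}{C}&\ge2M+P+\frac{H}{\sqrt{1+1/(2s)}}\ \ge\ ms^2+\frac{P+H^*+ms/2}{\sqrt{1+1/(2s)}}\\
&=ms^2+ms^2\sqrt{1+\frac1{2s}}\ \ge\ 2ms^2+\frac{ms}5.
\end{aligned}
\end{equation}
The last step uses $\sqrt{1+x}\ge1+2x/5$ for $x\in[0,1]$. Dividing \eqref{eq:player} by \eqref{eq:budget} yields
\[
\frac{\mathcal L}{\Lambda}\ge C\,\frac{20s+2}{20s+1}=C+\frac{C}{20s+1}.
\]
Since $1\le2C/\sqrt m$, we have $20s+1\le200C/\sqrt m+21\le242C/\sqrt m$. Thus (A2) holds with the stated constant.
\end{proof}

Iterating this step gives the main result.

\begin{thm}[Linear lower bound]\label{thm:main}
For all integers $k,m\ge1$, the space $\ell_2^{km}$ has a $\bigl(k\sqrt m/250,\ (150mk^2)^k\bigr)$-adversary. In particular, for every $d\ge1$,
\[
\frac d{250}\le\rho(\ell_2^d)\le d.
\]
\end{thm}

\begin{proof}
Let $C_k=(\sqrt m+1)/2+(k-1)\sqrt m/250$, so that $k\sqrt m/250\le C_k\le k\sqrt m$. We show by induction that $\ell_2^{km}$ has a $(C_k,(150mk^2)^k)$-adversary. Lemma~\ref{lem:cube} gives the case $k=1$. To pass from $k$ to $k+1$, apply Theorem~\ref{thm:step} with $C=C_k$. Here $s\le10k$, so the number of requests grows by a factor of at most $100mk^2+3\le150m(k+1)^2$.

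For the last assertion take $m=1$ and $k=d$, and use Lemma~\ref{lem:ratio} and \eqref{eq:sellke}.
\end{proof}

This adversary issues $\exp(O(d\log d))$ requests. By \eqref{eq:sellke}, any linear lower bound needs $\exp(\Omega(d))$ of them. Taking $m>1$ covers shorter sequences and matches \eqref{eq:sellke} up to a factor $O(\sqrt{\log d})$.

\begin{cor}\label{cor:horizon}
There is an absolute constant $c>0$ such that, for all $T\ge d\ge2$,
\[
\rho(\ell_2^d,T)\ge c\,\min\left\{d,\ \sqrt{\frac{d\log T}{\log d}}\right\}.
\]
\end{cor}

\begin{proof}
If $T<d^{10}$, use the bound $\sqrt d$ from Lemma~\ref{lem:cube}. Otherwise set
\[
k=\min\left\{d,\ \left\lfloor\frac{\log T}{10\log d}\right\rfloor\right\}\ge1,\qquad m=\left\lfloor\frac dk\right\rfloor\ge\frac d{2k}.
\]
Then $(150mk^2)^k\le(150d^2)^k\le d^{10k}\le T$. Playing the adversary of Theorem~\ref{thm:main} in a subspace of dimension $km$ gives $\rho(\ell_2^d,T)\ge\sqrt{dk/2}/250$, which is of the required order.
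\end{proof}

\section{General norms}\label{sec:norms}

\subsection{Arbitrary normed spaces}

Lower bounds for chasing pass from subspaces and quotients to the whole space. We can therefore use the following theorem.

\begin{thm}[Quotient of a subspace, Milman \cite{Milman}]\label{thm:milman}
There is an absolute constant $D$ such that every $d$-dimensional normed space $X$ has subspaces $F\subset E\subset X$ for which $n=\dim(E/F)\ge d/2$ and the Banach--Mazur distance from $E/F$ to $\ell_2^n$ is at most $D$.
\end{thm}

\begin{cor}\label{cor:allnorms}
Every $d$-dimensional normed space $X$ satisfies
\[
\frac{d}{500D}\le\rho(X)\le d.
\]
The lower bound also holds for \eqref{eq:cfc}, even with $2$-Lipschitz functions.
\end{cor}

\begin{proof}
Theorem~\ref{thm:milman} provides a linear map $A:E\to\ell_2^n$ with $\norm{A\x}_2\le\norm{\x}$, such that every $\p$ has a preimage of norm at most $D\norm{\p}_2$. Run the adversary of Theorem~\ref{thm:main} with $m=1$ and $k=n$. When it requests $K$, request
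\[
\{\x\in E:\ A\x\in K,\ \norm{\x}\le D\}.
\]
This set is compact and convex, and it is nonempty by (A4). Pass the image $A\x_t$ of each response back to the adversary. The player's length is at least that of the image path, hence at least $n/250$.

Now lift the increments of the path in (A3) one at a time. The lifted path has length at most $D$. It therefore stays in $B(\bz,D)$ and is feasible. After rescaling, Lemma~\ref{lem:ratio} gives $\rho(X)\ge n/(250D)$. The upper bound is \eqref{eq:sellke}.

For function chasing, replace each request $K_t$ by $f_t=2\dist(\cdot,K_t)$. This does not increase $\OPT$. If $\x_t'$ is a point of $K_t$ nearest to the response $\x_t$, and $\x_0'=\bz$, then
\[
\sum_t\norm{\x_t'-\x_{t-1}'}\le\sum_t\bigl(\norm{\x_t-\x_{t-1}}+f_t(\x_t)\bigr).
\]
A $\rho$-competitive algorithm for these functions thus gives one for bodies.
\end{proof}

\subsection{Exact ratio for the \texorpdfstring{$1$}{1}-norm}

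Condition \eqref{eq:sign} has a second consequence. It makes $\y_j$ move away from the player, so the player must travel about as far as $\y_j$ does. In the $1$-norm this travel is paid in full, and each coordinate adds a whole unit to the ratio.

\begin{thm}\label{thm:l1}
For every $d\ge1$, we have $\rho(\ell_1^d)=d$.
\end{thm}

\begin{proof}
Lemma~\ref{lem:cube} gives a $(1,2)$-adversary on the line. By \eqref{eq:sellke} and Lemma~\ref{lem:ratio}, it suffices to turn an adversary with constant $C$ in $\ell_1^d$ into adversaries in $\ell_1^{d+1}$ with constants arbitrarily close to $C+1$.

Fix integers $s>C+1/2$ and $n\ge3s$. We use episodes with $m=1$ and $w=s$, and we put $\beta=(C+1/2)/s<1$. Starting from $y_1=0$, do the following for $j=1,\ldots,n$.
\begin{enumerate}
\item If $|y_j|=1$, request the single point $(\bz,sy_j)$.
\item Let $(\bz,sz_j)$ be the player's position. If $|y_j|=1$, then $z_j=y_j$, and we take $g_j=y_j$. Otherwise take $g_j\in\{\pm1\}$ with $g_j(y_j-z_j)\le0$.
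\item Play an episode with weight $f_j(z)=1+g_jz$, and set $y_{j+1}=y_j-g_j/s$.
\end{enumerate}
Finally, request $\{\bz\}$. Condition \eqref{eq:sign} holds for every $j$, and each $y_j$ is a multiple of $1/s$ in $[-1,1]$.

We first bound the player's length. Lemma~\ref{lem:potential} with $z^*=0$ gives $\Phi_{n+1}\ge0$. Since $y_{n+1}^2\le1$, this means that
\[
\sum_{j=1}^nf_j(z_j)\ge n-s/2.
\]
Let $(\bz,sz_{n+1})$ be the position after the last episode. By \eqref{eq:sign} we have $|z_j-y_{j+1}|=|z_j-y_j|+1/s$, and therefore
\[
|z_{j+1}-z_j|\ge\frac1s+|z_j-y_j|-|z_{j+1}-y_{j+1}|.
\]
Let $U$ and $V$ now denote the total movement in the first $d$ coordinates and in the last coordinate. Summing the last display gives $V\ge n-2s$. Summing \eqref{eq:UV} over the episodes then shows that the player's length is
\[
U+V\ \ge\ C\sum_jf_j(z_j)+(1-\beta)V\ \ge\ (C+1-\beta)(n-2s).
\]

We turn to the idealized chaser. The requests of item~1 divide the episodes into runs. Consider a run of $r$ episodes that is followed by such a request. During this run $y_j$ goes from some $a\in\{0,\pm1\}$ to some $a'\in\{\pm1\}$. The chaser starts at $(\bz,sa)$, moves at once to $(\bz,sa')$, and then follows Lemma~\ref{lem:offline}(a). Over the run $\sum_jg_j=-s(a'-a)$, so its cost is at most
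\[
s|a'-a|+\sum_jf_j(a')=s|a'-a|+r-sa'(a'-a)=r.
\]
In the last run the chaser first moves to the origin, at cost at most $s$, and then pays at most $1$ per episode. Its total length is at most $n+s$.

Every request lies in the ball of radius $1+s\le(n+s)/2$. Dividing all requests by $n+s$ therefore gives an adversary with constant
\[
(C+1-\beta)\,\frac{n-2s}{n+s}.
\]
Let $n\to\infty$ and then $s\to\infty$.
\end{proof}

\section{Geometric descent for well-conditioned functions}\label{sec:kappa}

We now consider \eqref{eq:cfc} in Euclidean space. Assume that each $f_t$ is $\alpha_t$-strongly convex with $L_t$-Lipschitz gradient, where $L_t/\alpha_t\le\kappa$ and $\kappa$ is known. Let $\hat\x_t$ be the minimizer of $f_t$. Adding the same nonnegative amount to the player's cost and to $\OPT$ preserves any ratio of at least $1$. We may thus assume that $f_t(\hat\x_t)=0$.

Step~1 of Algorithm~\ref{alg:kappa} is the online balanced descent step of Chen, Goel and Wierman \cite{CGW}. Argue et al.\ \cite{AGG} obtain $O(\sqrt\kappa)$ with a step of this kind and $O(\kappa)$ with a step toward the minimizer. Geometric descent suggests a convex combination that gives a small weight to the more distant point, and Step~2 forms one.

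\begin{algorithm}[ht!]
\textbf{Set:} $\theta=\kappa^{-1/3}/10$ and $\x_0=\bz$.\\
\textbf{for} $t=1,2,\ldots$\\[4pt]
\begin{minipage}{0.92\textwidth}
\begin{enumerate}
\item \textbf{Compute $\z_t$:} Find $\lambda\ge0$ such that $\z_t=\prox_{\lambda f_t}(\x_{t-1})$ satisfies
\[
\norm{\z_t-\x_{t-1}}=f_t(\z_t)=:c_t.
\]
\item \textbf{Compute $\x_t$:} Move from $\z_t$ toward $\hat\x_t$ by the distance $\min\{\theta c_t,\norm{\z_t-\hat\x_t}\}$.
\end{enumerate}
\end{minipage}\\[4pt]
\textbf{end}
\caption{Balanced descent with a step toward the minimizer}
\label{alg:kappa}
\end{algorithm}

Here $\prox_{\lambda f}(\x)$ is the solution $\z$ of $\x-\z=\lambda\nabla f(\z)$. It is continuous in $\lambda$, equals $\x$ at $\lambda=0$, and tends to the minimizer of $f$ as $\lambda\to\infty$. The line search in Step~1 therefore has a solution.

\begin{lem}\label{lem:kappa}
For every $t$ and every point $\y$,
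\begin{equation}\label{eq:kappa}
\norm{\x_t-\y}+\frac{\theta c_t}2\le\norm{\x_{t-1}-\y}+3f_t(\y).
\end{equation}
\end{lem}

\begin{proof}
Write $\x=\x_{t-1}$ and $\x^+=\x_t$, and drop the other subscripts. If $c=0$, then $\x^+=\x$ and there is nothing to prove. If $f(\y)\ge c/2$, then \eqref{eq:kappa} follows from $\norm{\x^+-\x}\le(1+\theta)c$ and $\theta\le1/10$.

Assume from now on that $f(\y)<c/2$. Let $\n=(\x-\z)/c$, which is the unit vector along $\nabla f(\z)$. Convexity and the smoothness bound $\norm{\nabla f(\z)}^2\le2Lc$ give
\[
h:=\n^T(\z-\y)\ge\frac{c-f(\y)}{\norm{\nabla f(\z)}}\ge\sqrt{\frac c{8L}}.
\]
Projecting $\x-\y=(\z-\y)+c\n$ onto the directions of $\z-\y$ and of $\n$, we get
\begin{equation}\label{eq:obtuse}
\norm{\x-\y}\ge\norm{\z-\y}+\frac{ch}{\norm{\z-\y}}\qquad\text{and}\qquad\norm{\x-\y}\ge c.
\end{equation}
In particular, $\norm{\x^+-\y}\le\norm{\z-\y}+\theta c\le\norm{\x-\y}+\theta c$. This proves \eqref{eq:kappa} when $f(\y)\ge\theta c$.

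Suppose finally that $f(\y)<\theta c$. By strong convexity, $\y\in B(\hat\x,r)$ with $r=\sqrt{2\theta c/\alpha}$. Put $\delta=\norm{\z-\hat\x}$. There are three cases.

If $\delta\le4r$, then $\norm{\z-\y}\le5r$. Since $\kappa\theta^3=1/1000$,
\[
\frac h{\norm{\z-\y}}\ge\frac1{20\sqrt{\kappa\theta}}=\frac{\sqrt{1000}}{20}\,\theta\ge\frac{3\theta}2.
\]
Now \eqref{eq:obtuse} gives $\norm{\x^+-\y}\le\norm{\z-\y}+\theta c\le\norm{\x-\y}-\theta c/2$.

If $\delta>4r$ and $\delta\ge\theta c$, then $\x^+=(1-\tau)\z+\tau\hat\x$ with $\tau=\theta c/\delta$. By convexity of the norm and \eqref{eq:obtuse},
\begin{align*}
\norm{\x^+-\y}&\le\norm{\z-\y}-\tau\bigl(\norm{\z-\y}-\norm{\hat\x-\y}\bigr)\\
&\le\norm{\z-\y}-\tau(\delta-2r)\ \le\ \norm{\x-\y}-\theta c/2.
\end{align*}

If $4r<\delta<\theta c$, then $\x^+=\hat\x$. The left side of \eqref{eq:kappa} is at most $r+\theta c/2<c$, and the second inequality of \eqref{eq:obtuse} applies.
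\end{proof}

\begin{thm}[Optimal dimension-free ratio]\label{thm:kappa}
Algorithm~\ref{alg:kappa} is $126\,\kappa^{1/3}$-competitive in every dimension. In dimension $\lfloor\kappa^{2/3}\rfloor$, no algorithm has ratio smaller than $\kappa^{1/3}/4$.
\end{thm}

\begin{proof}
Let $\x_t^*$ be an optimal path, and define
\[
\Phi_t=\norm{\x_t-\x_t^*}+\sum_{i\le t}\left(\frac{\theta c_i}2-3f_i(\x_i^*)\right).
\]
Lemma~\ref{lem:kappa} with $\y=\x_t^*$ gives $\Phi_t\le\Phi_{t-1}+\norm{\x_t^*-\x_{t-1}^*}$. As $\Phi_0=0$, we obtain $(\theta/2)\sum_tc_t\le3\,\OPT$. Convexity gives $f_t(\x_t)\le f_t(\z_t)=c_t$, so step $t$ costs at most $(2+\theta)c_t$. The ratio is at most $6(2+\theta)/\theta\le126\,\kappa^{1/3}$.

The lower bound is due to Argue et al.\ \cite{AGG}, and we recall the argument. Let $d=\lfloor\kappa^{2/3}\rfloor$. For $t=1,\ldots,d$, choose $\sigma_t\in\{\pm1\}$ with $\sigma_t\e_t^T\x_{t-1}\le0$ and request
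\[
f_t(\x)=\sum_{i\le t}(x_i-\sigma_i)^2+\frac1\kappa\sum_{i>t}x_i^2.
\]
Each step costs the player at least $\min_{v\in[0,1]}\{v+(1-v)^2\}=3/4$. Moving once to $(\sigma_1,\ldots,\sigma_d)$ costs at most $\sqrt d+d^2/\kappa\le2\sqrt d$ in total. The ratio is thus at least $3\sqrt d/8\ge\kappa^{1/3}/4$. Randomization and the additive constant are removed as in Lemma~\ref{lem:ratio}, using the dilations $\lambda f_t(\cdot/\lambda)$.
\end{proof}

\section{Conclusions}

A potential that increases along a sequence chosen by the adversary, applied recursively through the lifted requests \eqref{eq:lift}, shows that chasing convex bodies has competitive ratio $\Theta(d)$ in every normed space. Sellke's algorithm is therefore optimal up to an absolute constant for every norm, and exactly optimal for $\ell_1^d$. In Euclidean space, general requests are harder than nested ones by a factor $\Omega(\sqrt{d/\log d})$. For well-conditioned functions, the best dimension-free ratio is $\Theta(\kappa^{1/3})$.

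We have not optimized the constant $1/250$. Since the ratio equals $d$ for both $\ell_1^d$ and $\ell_\infty^d$, it is natural to ask whether $\rho(\ell_2^d)=d$, or even whether $\rho(X)=d$ for every norm. A second question is whether the factor $\sqrt{\log d}$ between Corollary~\ref{cor:horizon} and \eqref{eq:sellke} can be removed, and from which side.

\end{document}
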